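\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\vac}{\mathbf 1}
\newcommand{\hV}{\widehat V}
\newcommand{\hR}{\widehat R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}

\title[Modular characters and the quasi-lisse property]
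{Vertex operator algebras with modular character are quasi-lisse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the converse of the modularity theorem of Arakawa and Kawasetsu.
A simple, self-contragredient, finitely strongly generated vertex operator
algebra of CFT type is quasi-lisse if and only if its character satisfies a
modular linear differential equation. The main step needs neither simplicity
nor self-duality: the associated variety has finitely many symplectic leaves
as soon as the Euler vector field is tangent to all of them. We obtain this by
splitting off a $\beta\gamma$ system at each point, applying first positive
modes to powers of the conformal vector, and using positivity theorems for
foliations. It also follows that a simple, finitely strongly generated vertex
operator algebra of CFT type is quasi-lisse exactly when its irreducible
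positive-energy modules have finitely many lowest conformal weights.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Let $V$ be a finitely strongly generated vertex operator algebra of CFT type,
with character $\chi_V(\tau)=\operatorname{tr}_Ve^{2\pi i\tau(L_0-c/24)}$.
In this paper we show that $\chi_V$ decides whether $V$ is quasi-lisse,
provided that $V$ is simple and self-contragredient. The precise statement is
Theorem~\ref{thm:main}.

Arakawa and Kawasetsu \cite{AK} introduced the quasi-lisse condition, namely
that the associated variety $X_V$ has finitely many symplectic leaves, as a
sufficient condition for modularity. They proved that it forces $\chi_V$ to
satisfy a modular linear differential equation (MLDE), extending Zhu's work
\cite{Zhu} on the $C_2$-cofinite case. Their theorem underlies the equations
for Schur indices found by Beem and Rastelli \cite{BR}, and it has recently
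been developed further in \cite{AvEL}. To our knowledge the converse has
remained open. It asks for a finiteness property of a Poisson variety to be
recovered from a sequence of dimensions.

Our method comes from the classification of quasi-lisse affine vertex algebras
by Adamovi\'c, Dai and Sun \cite{ADS}. In their Lemma~2.1, a first positive
mode acts on $C_2$ symbols as a derivative transverse to the adjoint orbits.
Applying this to all the relations of the vertex algebra constrains its
variety. They isolate the transverse directions at a semisimple point by a
parabolic Wakimoto homomorphism. We carry both devices over to an arbitrary
point of an arbitrary associated variety. In the affine case, the last step is
the classical finiteness of the set of nilpotent, or equivalently conical,
orbits. In general this finiteness has to be proved, and it is our main task.

The closest earlier result is due to Dong, Gao, Ren and Zhu \cite{DGRZ}, see
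also \cite{DRXZ} for unitary algebras. For simple $V$, they show that
finite dimensionality of Zhu's algebra $A(V)$ implies $C_2$-cofiniteness. When
the conformal vector is merely algebraic in $A(V)$, they show that the Euler
vector field is tangent to every leaf of $X_V$. Theorem~\ref{thm:leaves}
turns this conclusion into quasi-lisseness. We also use the graded vertex
algebra that they attach to a point, and their idea of comparing its character
with that of $V$.

\subsection{Notation and scope}
Throughout, $V=\bigoplus_{n\in\Z_{\ge0}}V_n$ is a purely even, finitely
strongly generated vertex operator algebra with $V_0=\C\vac$, conformal vector
$\omega$ and translation operator $\partial=L_{-1}$. Li's filtration $F^pV$
is spanned by the vectors $a^1_{(-1-j_1)}\cdots a^l_{(-1-j_l)}\vac$ with
$j_i\ge0$ and $\sum j_i\ge p$. Its associated graded space is a commutative
differential algebra generated by $R=V/F^1V$, see \cite{Li05}. The algebra $R$
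has product $a_{(-1)}b$ and Poisson bracket $\{a,b\}=a_{(0)}b$, and
$X_V=\operatorname{Specm}R$. We regard a point $x\in X_V$ also as a linear
functional on $V$. Its \emph{rank} is the rank of the form $\{a,b\}(x)$.

Let $E$ be the Euler derivation of $R$ induced by $L_0$. We consider the
condition
\begin{equation}\label{eq:E}\tag{E}
 \text{for each $x\in X_V$ there is $b\in R$ with }
 (Ea)(x)=\{b,a\}(x)\text{ for all }a\in R.
\end{equation}
It says that $E$ is tangent to every symplectic leaf. For a graded vector
space $U$, set
$$
 H_U(t)=\sum_d(\dim U_d)e^{-td},\qquad
 g(U)=\limsup_{t\to0^+}\,t\log H_U(t).
$$
Finite strong generation gives $g(V)<\infty$. All MLDEs are monic and of weight
zero, as in \cite{AK}.

\subsection{Characterization of quasi-lisse vertex operator algebras}
\begin{theorem}\label{thm:main}
Suppose that $V$ is simple and self-contragredient. The following conditions
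are equivalent.
\begin{enumerate}
\item $V$ is quasi-lisse.
\item $\chi_V$ satisfies an MLDE.
\item The functions $\chi_V\circ\gamma$, $\gamma\in\mathrm{SL}_2(\Z)$, span a
finite-dimensional space.
\item $\limsup_{t\to0^+}H_V(t)e^{-g(V)/t}>0$.
\end{enumerate}
If they fail, then $H_V(t)e^{-g(V)/t}=O(t^{1/2})$ as $t\to0^+$.
\end{theorem}

The proof rests on the following criterion. It makes no assumption of
simplicity or self-duality, and its proof is independent of \cite{DGRZ}.

\begin{theorem}\label{thm:leaves}
The vertex operator algebra $V$ is quasi-lisse if and only if it satisfies
\eqref{eq:E}.
\end{theorem}

Together with \cite{DGRZ}, this also characterizes quasi-lisseness by
representation theory.

\begin{corollary}\label{cor:zhu}
Suppose that $V$ is simple. The following conditions are equivalent.
\begin{enumerate}
\item $V$ is quasi-lisse.
\item $A(V)$ has finitely many primitive ideals.
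\item The irreducible $\Z_{\ge0}$-gradable weak $V$-modules have finitely many
lowest conformal weights.
\item The class of $\omega$ in $A(V)$ is algebraic over $\C$.
\end{enumerate}
\end{corollary}

\subsection{How we prove that the number of leaves is finite}
Assume \eqref{eq:E}. Section~\ref{sec:slice} splits the completion of $V$ at a
point into a $\beta\gamma$ system and a transverse factor $W$. This is a chiral
form of the decompositions of Weinstein \cite{Wei} and Losev \cite{Los}. It is
related to the decoupling of free fields in \cite{GS} and to the realizations
in \cite{BMR}. The factor $W$ inherits a grading, whose weights need not be
positive.

Section~\ref{sec:powers} shows that the $m$th power of the transverse conformal
vector lies in $F^{m-o(m)}$. Applying a first positive mode $m$ times to this
relation shows that the Euler field vanishes on any Poisson subvariety of the
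slice that has no positive weights. In Section~\ref{sec:liouville} we deduce
that the Liouville form of the leaves has no poles.

The leaves of an irreducible Poisson subvariety $Y$ define a foliation with
positive anticanonical class on the projectivization of $Y$. The absence of
poles makes the singularities of this foliation mild. By the theorems of
Campana and P\u aun \cite{CP}, it must then be the whole tangent sheaf, see
Section~\ref{sec:foliation}. This last argument follows the pattern of
\cite{KMM,AD}.

\subsection{How the character detects a nonconical leaf}
If \eqref{eq:E} fails at $x$, then $\omega$ gives a central weight-one vector in
the algebra attached to $x$ in \cite{DGRZ}. The corresponding oscillators
contribute a factor $t^{1/2}$ to an upper bound for $H_V(t)$. Modularity in
weight zero does not allow this factor. Section~\ref{sec:growth} proves the
estimates without any hypothesis on $A(V)$ and completes the proofs.

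\section{Completion at a point and the transverse factor}\label{sec:slice}
We first construct the completion of $V$ at a point, then split off the
directions along the leaf. In Sections~\ref{sec:slice} and~\ref{sec:powers} the
ground field is any algebraically closed extension $\kk$ of $\C$, and $V$ stands
for $V\otimes\kk$. The locus where \eqref{eq:E} fails is constructible in
$\operatorname{Spec}R$, since it is given by rank conditions. Hence \eqref{eq:E}
implies that $E$ is a linear combination of Hamiltonian derivations at every
point with values in any field.

\subsection{Filtrations defined by marked letters}
We use the commutator formula, the iterate formula and skew-symmetry:
\begin{align}
 [a_{(m)},b_{(n)}]&=\sum_{j\ge0}\binom mj(a_{(j)}b)_{(m+n-j)},\label{eq:comm}\\
 (a_{(m)}b)_{(n)}&=\sum_{j\ge0}(-1)^j\binom mj
   \bigl(a_{(m-j)}b_{(n+j)}-(-1)^mb_{(m+n-j)}a_{(j)}\bigr),\label{eq:iter}\\
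 a_{(m)}b&=\sum_{j\ge0}(-1)^{m+j+1}\frac{\partial^j}{j!}\,b_{(m+j)}a.
   \label{eq:skew}
\end{align}
A \emph{word} is an expression $a^1_{(m_1)}\cdots a^l_{(m_l)}\vac$, with
\emph{letters} $a^i\in V$ and \emph{depth} $\sum(-m_i-1)$. It is a
\emph{monomial} if all $m_i<0$. Some letters may be marked, according to one of
two rules:
\begin{enumerate}
\item[(a)] for a fixed $x\in X_V$, letters in $\ker x$ may be marked, and each
mark has value $\frac12$,
\item[(b)] for a fixed $0<\mu<1$, the letter $\omega$ may be marked, and each
mark has value $\mu$.
\end{enumerate}
The \emph{order} of a word is its depth plus the values of its marks. Let
$G^c_k$ be the span of the monomials of order at least $c$ with at most $k$
marks, and define $G^{>c}_k$ similarly.

\begin{lemma}\label{lem:words}
Under either rule,
$(G^c_k)_{(n)}G^{c'}_{k'}\subseteq G^{c+c'-n-1}_{k+k'}$. Under rule
\textup{(b)},
$$
 \cR_\mu=\bigoplus_{c,k}G^c_k/(G^{>c}_k+G^c_{k-1})
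$$
is a commutative differential algebra, generated by $R=G^0_0/G^{>0}_0$ and by
the symbol $\xi$ of $\omega\in G^\mu_1$.
\end{lemma}
\begin{proof}
Interchange two adjacent modes of a word by \eqref{eq:comm}, leaving $a_{(j)}b$
unmarked. The $j$th term gains $j+1$ in depth and loses at most two marks.
Under (a) its order does not decrease. Under (b) its order increases, except
possibly when both letters are marked and $j=0$. In that case
$(\partial\omega)_{(n)}=-n\omega_{(n-1)}$ gives an increase of $2-2\mu$.

Move nonnegative modes to the right and induct on length. This shows that every
word of order at least $c$ with at most $k$ marks lies in $G^c_k$. The inclusion
now follows from \eqref{eq:iter}, by induction on the length of the first
factor. Under (b), the strict increase shows that the modes of the generators
of $\cR_\mu$ commute.
\end{proof}

\subsection{The completion}
Fix $x\in X_V$ with maximal ideal $\mathfrak m$, and set $I^d=\bigcup_kG^d_k$ under
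rule (a). Then $I^{1/2}=\ker x$, $F^pV\subseteq I^p$, and $I^d$ has image
$\mathfrak m^{2d}$ in $R$. Each $F^pV/F^{p+1}V$ is a finite $R$-module, so $I^d$
has finite codimension. Set
$$
 \hV=\varprojlim V/I^d.
$$
All products extend continuously to this linearly compact space. Formulas
\eqref{eq:comm}--\eqref{eq:skew} remain valid as convergent series, because
$a_{(-j-1)}V\subseteq I^j$ for every $a$. We extend the filtrations to $\hV$ by
taking closures. Then $\hV/F^1\hV$ is the completion $\hR$ of $R$ at $x$.
The closures of the spaces in rule (b) define a commutative differential
$\hR$-algebra $\widehat\cR_\mu$. The image of $\cR_\mu$ is dense in each of its
graded pieces.

The next lemma converts a relation in $\hV$ into a relation in $V$. Choose
finitely many homogeneous strong generators, and subtract scalars to obtain
$v_i\in\ker x$.

\begin{lemma}\label{lem:descent}
Let $N\subseteq V$ be a subspace which contains some $F^pV$ and is stable under
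all negative modes. If $v\in V$ lies in the closure of $N$, then $v-Qv\in N$ for
a noncommutative polynomial $Q$ without constant term in the negative modes of
the $v_i$.
\end{lemma}
\begin{proof}
Set $M=V/N$. Let $B\subseteq\operatorname{End}M$ be the algebra generated by all
negative modes, and let $\mathfrak n\subseteq B$ be the Lie algebra generated by
those of the $v_i$. By \eqref{eq:comm}, each commutator raises depth. Hence
$\mathfrak n$ is nilpotent and finite dimensional, and
$(\operatorname{ad}\mathfrak n)^pB=0$. In particular,
$B\mathfrak n^{k+p}M\subseteq\mathfrak n^kM$. Also $M=U(\mathfrak n)\vac$.

The $B$-module $M/B\mathfrak n^{k+p}M$ is finite dimensional. Filtering it by the
images of the $F^iV$ shows that all its composition factors are $R/\mathfrak m$.
A monomial of large order has depth at least $p$ or has many marks, so it
vanishes in this module. Thus the image of $I^d$ lies in $\mathfrak n^kM$ for
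large $d$, and $v\in\bigcap_k\mathfrak n^kM$.

The augmentation ideal of $U(\mathfrak n)$ is generated by a centralizing
sequence, so it has the Artin--Rees property \cite[\S4.2]{MR}. Applying this to
the submodule $U(\mathfrak n)v$ gives $v\in\mathfrak nU(\mathfrak n)v$ in $M$.
\end{proof}

\subsection{Splitting off the leaf}
Let $2s$ be the rank of $x$.

\begin{lemma}\label{lem:darboux}
There are $\phi^1,\ldots,\phi^{2s}\in\hV$, vanishing at $x$, and an invertible
scalar matrix $(\Omega^{ab})$ such that
$\phi^a_{(m)}\phi^b=\delta_{m,0}\Omega^{ab}\vac$ for all $m\ge0$.
\end{lemma}
\begin{proof}
Start with $\phi^a\in\ker x$ for which $\Omega^{ab}=\{\phi^a,\phi^b\}(x)$ is
invertible. Suppose that
$$
 c^{ab}_m:=\phi^a_{(m)}\phi^b-\delta_{m,0}\Omega^{ab}\vac\in I^{d-m}
 \qquad(m\ge0).
$$
This holds for $d=\frac12$. We show how to replace $d$ by $d+\frac12$.

We work with symbols in $\gr_IV$, where the $\phi^a$ satisfy the desired
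relations. Let $\phi_a$ be the linear combinations with
$\phi^a_{(0)}\phi_b=\delta^a_b\vac$, and set $y_{a,m}=(\phi_a)_{(-m-1)}$ for
$m\ge0$. The operators $\phi^a_{(m)}$ are locally nilpotent and act as
$\partial/\partial y_{a,m}$. Hence $N=\sum y_{a,m}\phi^a_{(m)}$ is diagonalizable
with eigenvalues in $\Z_{\ge0}$. It commutes with $\partial$. Equations
\eqref{eq:comm} and \eqref{eq:skew} give
\begin{align*}
 \phi^{a'}_{(m')}c^{ab}_m-\phi^a_{(m)}c^{a'b}_{m'}
 &=\sum_j\binom{m'}j(c^{a'a}_j)_{(m+m'-j)}\phi^b=:S_{a',m'},\\
 c^{ab}_m&=-\sum_{j\ge m}(-1)^j(c^{ba}_j)_{(m-j-1)}\vac.
\end{align*}
Set $e^b=\sum y_{a',m'}c^{a'b}_{m'}$. The first identity gives
$$
 \phi^a_{(m)}e^b=(N+1)c^{ab}_m-\sum y_{a',m'}S_{a',m'}.
$$
Expanding $e^a_{(m)}$ by \eqref{eq:iter} and using the second identity gives
$$
 e^a_{(m)}\phi^b=\sum y_{a',m'}S_{a',m'}+c^{ab}_m.
$$
The sum of these expressions is $(N+2)c^{ab}_m$.

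For $n\ge0$ the map $v\mapsto v_{(n)}\phi^b$ lowers $N$ by one, by
\eqref{eq:skew}. Both identities therefore hold for each $N$-eigencomponent of
$c$, and we may replace $c$ by $(N+2)^{-1}c$ in the definition of $e^b$. Then
$\phi^a_{(m)}e^b+e^a_{(m)}\phi^b=c^{ab}_m$. Subtract from $\phi^a$ a lift of $e^a$
to $I^{d+1/2}$. The quadratic error lies in $I^{2d-m}\subseteq I^{d+1/2-m}$, so
this increases $d$. The successive corrections converge in $\hV$.
\end{proof}

Define $y_{a,m}$ on $\hV$ by the same formula, and let $W$ be the common kernel
of the $\phi^a_{(m)}$, $m\ge0$. It is closed under all products, and its modes
commute with those of the $\phi^a$. The Taylor projector
$$
 P=\prod_{a,m}\ \sum_{k\ge0}\frac{(-1)^k}{k!}\,y_{a,m}^k(\phi^a_{(m)})^k
$$
converges, since $y_{a,m}$ raises the filtration $I$ by $m+\frac12$. Taylor's
formula identifies $\hV$ with $W[[y_{a,m}]]$, and $P$ with evaluation at $y=0$.
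The map $P$ commutes with $\partial$ and with the modes of $W$. By
\eqref{eq:skew},
\begin{equation}\label{eq:P}
 P(w_{(n)}v)=w_{(n)}Pv,\qquad P(v_{(n)}w)=(Pv)_{(n)}w
 \qquad(v\in\hV,\ w\in W).
\end{equation}
Modulo $F^1\hV$ we obtain $\hR=R_W[[\phi^1,\ldots,\phi^{2s}]]$. Here $R_W$, the
image of $W$, is the Poisson centralizer of the $\phi^a$, and $P$ induces
evaluation at $\phi=0$. The bracket of $R_W$ vanishes at $x$.

Let $u_1,\ldots,u_n\in W$ lift generators of the maximal ideal of $R_W$.
Polynomials in the $\phi^a$ and $u_i$ are dense in $\hR$. By successive
approximation, the monomials in these letters of depth at least $p$ span a dense
subspace of $F^p\hV$. The map $P$ kills those containing some $\phi^a$ and fixes
the others. Hence $F^pW:=W\cap F^p\hV=P(F^p\hV)$ is topologically spanned by the
monomials in the $u_i$ of depth at least $p$.

\subsection{The transverse grading}
From now until the end of Section~\ref{sec:liouville}, assume \eqref{eq:E}.
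Set $D=PL_0|_W$. By \eqref{eq:P},
\begin{equation}\label{eq:D}
 D(a_{(n)}b)=(Da)_{(n)}b+a_{(n)}Db-(n+1)a_{(n)}b.
\end{equation}
On $R_W$ it induces the derivation $a\mapsto(Ea)|_{\phi=0}$. For $a\in R_W$ all
brackets with $a$ vanish at $x$, so $(Da)(x)=0$ by \eqref{eq:E}.

Consequently $D$ preserves the closed span of the monomials of order at least
$d$, under rule (a), with letters in $W$. These subspaces have finite
codimension and tend to zero. Thus $W$ is the product of the generalized
eigenspaces of $D$, defined by passing to the limit. Choose a $\Q$-linear map
$\kk\to\Q$ fixing $1$, and call the image of an eigenvalue its \emph{weight}. We
obtain
$$
 W=\prod_{\lambda\in\Q}W_\lambda,\qquad
 (W_\lambda)_{(n)}W_{\lambda'}\subseteq W_{\lambda+\lambda'-n-1}.
$$
The spaces $F^pW$ and $R_W$ are graded in the same sense. We take each $u_i$
homogeneous, of weight $\lambda_i$, and call it \emph{positive} if $\lambda_i>0$.

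Let $T$ be the weight-two component of $P\omega$. By \eqref{eq:P} and comparison
of weights,
\begin{equation}\label{eq:T}
 T_{(0)}=\partial,\quad T_{(1)}=D\quad\text{on }W,
 \qquad \omega-T\in F^1\hV.
\end{equation}
For the last assertion, note that the class of $\omega$ is Poisson central. It
therefore lies in $R_W$, and there it has $D$-eigenvalue two.

\begin{lemma}\label{lem:rank}
A point of $\hR$ with values in a field has rank at least $2s$. If its rank is
$2s$, every element of $R_W$ of nonzero weight vanishes there.
\end{lemma}
\begin{proof}
The rank is $2s$ plus the rank of the restriction to $R_W$. Suppose that the
latter is zero. Keep this restriction and send the $\phi^a$ to zero. At the
resulting point all brackets with $a\in R_W$ vanish, so $Da$ vanishes by
\eqref{eq:E}. Finally, $D$ is bijective in each nonzero weight.
\end{proof}

\section{Powers of the conformal vector and first positive modes}
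\label{sec:powers}
Write $T^m=T_{(-1)}^m\vac$. We first prove that $T^m$ lies deep in Li's
filtration. We then differentiate this relation with a first positive mode.

\subsection{The depth of \texorpdfstring{$T^m$}{the powers}}
\begin{proposition}\label{prop:depth}
For every $x\in X_V$ and $0<\nu<1$, one has $T^m\in F^{\lceil\nu m\rceil}W$ for
all sufficiently large $m$.
\end{proposition}
\begin{proof}
For $0<\mu<1$, let $Z_\mu\subseteq X_V$ be the zero set of the radical ideal
$$
 \{b\in R:\ b\xi\text{ is nilpotent in }\cR_\mu\}.
$$

First, we prove the assertion at a point $x$ of rank $2s$, assuming that all
points of all $Z_\mu$ have rank at most $2s$. Choose $\nu<\nu'<\mu<1$.
By Lemma~\ref{lem:rank}, $u_i\xi$ is nilpotent in $\widehat\cR_\mu$ for each
positive $u_i$. In characteristic zero the nilradical is a radical differential
ideal. Hence
\begin{equation}\label{eq:nil}
 (\partial^ju_i)(\partial^{j'}\xi)\ \text{ is nilpotent for all $j,j'\ge0$ and
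 all positive $u_i$.}
\end{equation}

Call a monomial \emph{standard} if its letters are among the $\phi^a$, the $u_i$
and a marked letter $T$. By \eqref{eq:T}, $T$ has symbol $\xi$. By successive
approximation, the standard monomials of order at least $c$ with at most $k$
marks topologically span the closure of $G^c_k$.

Suppose that $T^m\notin F^{\lceil\nu m\rceil}W$. Choose a continuous functional
$\psi$ on $\hV$ which factors through the projections $\hV\to W\to W_{2m}$,
vanishes on $F^{\lceil\nu m\rceil}\hV$, and is nonzero on $T^m$. Consider the
standard monomials of order at least $\nu'm$ on which $\psi$ is nonzero. They
include $T^m$, and their depths are less than $\nu m$. Choose one, $v$, with the
least number $k$ of marks and, for this $k$, the greatest depth $p$. Set
$c=p+\mu k$. Then $\psi$ kills $G^{>c}_k+G^{\nu'm}_{k-1}$, so the symbol of $v$ in
$\widehat\cR_\mu$ is nonzero.

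Since $c\ge\nu'm$ and $p<\nu m$, we have $k>(\nu'-\nu)m$. Erasing one mark
places $v$ in the closure of $G^{c-\mu}_{k-1}$, so $c-\mu<\nu'm$. The monomial $v$
contains no $\phi^a$ and has weight $2m$. Its letters $u_i$ therefore have total
weight
$$
 2m-p-2k\ \ge\ 2m-2c/\mu\ >\ 2(1-\nu'/\mu)m-2.
$$
Thus, for some $\delta>0$ independent of $m$ and all large $m$, the monomial $v$
has at least $\delta m$ marked letters and at least $\delta m$ positive letters.
Its depth is less than $m$, so at least $\delta m/2$ letters of each kind carry
at most $2/\delta$ derivatives. The finitely many elements \eqref{eq:nil} with
$j,j'\le2/\delta$ generate a nilpotent ideal. Hence the symbol of $v$ is zero for
large $m$, a contradiction.

Second, we show that all $Z_\mu$ are empty, so that the first step applies at
every point. Otherwise choose $x$ of maximal rank in $\bigcup_\mu Z_\mu$, say
$x\in Z_\mu$. The first step applies at $x$. Taking $\nu>\mu$ there gives
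$\xi^m=0$ in $\widehat\cR_\mu$ for some $m$. Thus $\omega_{(-1)}^m\vac$ lies in the
closure of $G^{>\mu m}_m+G^{\mu m}_{m-1}$. Apply Lemma~\ref{lem:descent} and take
symbols. We obtain $b\xi^m=0$ in $\cR_\mu$, where $b$ is the class of
$(1-Q)\vac$. Since $b(x)=1$, this contradicts $x\in Z_\mu$.
\end{proof}

\subsection{Differentiation by a first positive mode}
Let $\mathfrak a$ be the smallest Poisson ideal of $R_W$ containing the positive
$u_i$. The next proposition takes the place of the differential equation in
\cite[Lemma~2.1]{ADS}.

\begin{proposition}\label{prop:mode}
For every $w\in R_W$, some power of $Dw$ belongs to $\mathfrak a$.
\end{proposition}
\begin{proof}
Let $\mathfrak k\subseteq W$ be the preimage of $\mathfrak a$. It contains $T$,
since $T$ has positive weight. Let $K^c$ be the closed span of the monomials with
letters in $W$ for which the depth plus the number of letters in $\mathfrak k$ is
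at least $c$. Then $K^1\subseteq\mathfrak k$.

First, we claim that
\begin{equation}\label{eq:lower}
 a_{(n)}K^c\subseteq K^{c-n}\qquad(a\in W,\ n\ge0).
\end{equation}
Induct on the length of a monomial $b_{(-1-j)}v$. Commuting $a_{(n)}$ past its
first mode produces the terms $(a_{(i)}b)_{(n-i-j-1)}v$, $0\le i\le n$. If this
mode is negative, the term lies in $K^{c-n}$: for $i=0$ use
$a_{(0)}\mathfrak k\subseteq\mathfrak k$, and for $i>0$ the extra depth compensates
for the possible loss of a letter in $\mathfrak k$. If the mode is nonnegative,
the induction hypothesis applied to $v$ gives the same inclusion.

Next, lift $w$ to $W$ and set $v_k=(Dw)_{(-1)}^kT^{m-k}\in K^{m-k}$. We claim that
\begin{equation}\label{eq:step}
 w_{(1)}v_k\equiv(m-k)v_{k+1}\pmod{K^{m-k}}\qquad(0\le k<m).
\end{equation}
Indeed, $[w_{(1)},a_{(-1)}]=(w_{(0)}a)_{(0)}+(w_{(1)}a)_{(-1)}$. For $a=Dw$ this
operator preserves every $K^c$. For $a=T$, equations \eqref{eq:skew} and
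\eqref{eq:T} give $w_{(0)}T\in\partial W$ and $w_{(1)}T=Dw+\partial b$ for some
$b\in W$. The commutator is then $(Dw)_{(-1)}+b_{(-2)}$, and its second term
contributes to $K^{m-k}$. Finally, $[T_{(-1)},(Dw)_{(-1)}]$ is a sum of modes of
index at most $-3$, since $T_{(0)}=\partial$. Hence $(Dw)_{(-1)}$ can be moved to
the left modulo $K^{m-k}$. This proves \eqref{eq:step}, and with
\eqref{eq:lower} it gives
$$
 w_{(1)}^mT^m\equiv m!\,(Dw)_{(-1)}^m\vac\pmod{\mathfrak k}.
$$

By \eqref{eq:lower}, it remains to find $m$ with $T^m\in K^{m+1}$. Choose
$\Lambda\ge1$ bounding the $\lambda_i$, and $\nu<1$ with
$\nu+(2-\nu)/\Lambda>1$. For large $m$, Proposition~\ref{prop:depth} places $T^m$
in the closed span of the monomials in the $u_i$ of weight $2m$ and depth
$p\ge\nu m$. If such a monomial has $l$ positive letters, then
$p+\Lambda l\ge2m$. Therefore $p+l\ge\nu m+(2-\nu)m/\Lambda>m$.
\end{proof}

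\section{Regularity of the Liouville form}\label{sec:liouville}
Contracting the symplectic form of a leaf with $E$ gives its Liouville form. We
test this form on formal families of curves lying in leaves. The transverse
grading lets us push such a family towards points of larger rank.

A \emph{family} is a homomorphism $\gamma:R\to\kk[[t,z]]$, for some algebraically
closed $\kk\supseteq\C$, such that
\begin{equation}\label{eq:family}
 \partial_z\gamma(a)=\sum_if_i\,\gamma(\{b_i,a\})\qquad(a\in R)
\end{equation}
for finitely many $b_i\in R$ and $f_i\in\operatorname{Frac}\kk[[t,z]]$. Set
$$
 \Theta(\gamma)=\sum_if_i\,\gamma(Eb_i).
$$
By \eqref{eq:E} we can write $\gamma\circ E=\sum_jh_j\gamma(\{a_j,\cdot\})$. Then
$\Theta(\gamma)=-\sum_jh_j\partial_z\gamma(a_j)$, so $\Theta(\gamma)$ is
independent of the choices in \eqref{eq:family}. If $\gamma$ factors through a
completion $\hR$, the chain rule allows us to take the $b_i$ in $\hR$.

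\begin{proposition}\label{prop:regular}
Every family satisfies $\ord_t\Theta(\gamma)\ge0$. The inequality is strict if
$\gamma\bmod t$ is independent of $z$.
\end{proposition}
\begin{proof}
Let $2s$ be the rank of the $\kk((z))$-point $\gamma\bmod t$. We use descending
induction on $s$, for all $\kk$ at once. Substitute $z+\zeta$ for $z$ and replace
$\kk$ by an algebraic closure of $\kk((\zeta))$. This preserves $\ord_t$ and
ensures that $x=\gamma|_{t=z=0}$ has rank $2s$. Extend $\gamma$ continuously to
the completion $\hR=R_W[[\phi]]$ at $x$. In \eqref{eq:family} we use the
Hamiltonians $\phi^a$ and $u_i$, with coefficients $f'_a$ and $f_i$.

First, we remove the coordinates $\phi^a$. Extend $D$ to $\hR$ by $D\phi^a=0$, and
set $E_0=\frac12\sum\phi^a\partial/\partial\phi^a$. Then $E-E_0-D$ is a Poisson
derivation. By the formal Poincar\'e lemma, it agrees on the $\phi^a$ with
$\{j,\cdot\}$ for some $j\in\hR$ with $j|_{\phi=0}=0$. The difference kills the
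$\phi^a$ and hence preserves $R_W$. Its values on $R_W$ vanish at $\phi=0$, so it
is zero. Therefore
$$
 \Theta(\gamma)=\sum_if_i\gamma(Du_i)
   +\tfrac12\sum_af'_a\gamma(\phi^a)-\partial_z\gamma(j).
$$
The $f'_a$ are linear combinations of the $\partial_z\gamma(\phi^b)$, so the last
two terms obey both bounds of the proposition. The first term is $\Theta$ of the
family which agrees with $\gamma$ on $R_W$ and kills the $\phi^a$. We may thus
assume $\gamma(\phi^a)=0$, and it suffices to prove $\ord_t\Theta(\gamma)>0$.

If $\gamma(\mathfrak a)=0$, then $\Theta(\gamma)=0$ by
Proposition~\ref{prop:mode}. Otherwise $\gamma$ is nonzero on an iterated bracket
$\{b_1,\{\ldots,\{b_l,u_i\}\ldots\}\}$ with $b_1,\ldots,b_l\in R_W$ and $u_i$
positive. For $c_1,\ldots,c_l\in\kk$, consider the Poisson automorphism
$$
 \varphi=\exp(tc_1\{b_1,\cdot\})\cdots\exp(tc_l\{b_l,\cdot\})
$$
of $R_W[[t]]$. The coefficient of $c_1\cdots c_l$ in $\gamma(\varphi u_i)$ is
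nonzero, so $\gamma(\varphi u_i)\ne0$ for a suitable choice. The composite
$\gamma\circ\varphi$ is a family congruent to $\gamma$ modulo $t$. Since
$[D,\{b,\cdot\}]=\{Db-b,\cdot\}$, we have $\varphi D\varphi^{-1}=D+\{j',\cdot\}$
with $j'\in tR_W[[t]]$. Hence
$\Theta(\gamma\circ\varphi)=\Theta(\gamma)-\partial_z\gamma(j')$, and we may assume
that $\gamma$ is nonzero on a positive generator.

Finally, we rescale. By Lemma~\ref{lem:rank}, the rational number
$$
 c=\min_{\lambda_i>0}\ \ord_t\gamma(u_i)/\lambda_i
$$
is positive. Let $\epsilon$ be a new variable and set $\kappa=\epsilon t^{-c}$. For
$a=\sum_\lambda a_\lambda\in R_W$, define
$$
 \gamma'(a)=\sum_\lambda\kappa^\lambda\gamma(a_\lambda),\qquad
 \gamma'(\phi^a)=0.
$$
No $\gamma'(u_i)$ involves a negative power of $t$, and those with
$\lambda_i\le0$ vanish at $t=z=0$. When a power series in the $u_i$ is evaluated,
a fixed coefficient in $t,z$ therefore involves only bounded powers of the
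generators with $\lambda_i\le0$. The remaining sum converges
$\epsilon$-adically. Thus $\gamma'$ is a homomorphism to $\kk'[[t^{1/e},z]]$ for
some $e\ge1$, where $\kk'$ is an algebraic closure of $\kk((\epsilon))$.

The bracket has weight $-1$. Hence $\gamma'$ satisfies \eqref{eq:family} with
coefficients $\kappa^{1-\lambda_i}f_i$, and $\Theta(\gamma')=\kappa\Theta(\gamma)$.
By the choice of $c$, some positive $u_i$ does not vanish at the point
$\gamma'\bmod t^{1/e}$. This point has rank greater than $2s$, by
Lemma~\ref{lem:rank}. The induction hypothesis gives
$\ord_t\Theta(\gamma')\ge0$, that is, $\ord_t\Theta(\gamma)\ge c>0$.
\end{proof}

\section{Foliations and finiteness of the set of leaves}\label{sec:foliation}
We return to the ground field $\C$ and prove Theorem~\ref{thm:leaves}.
A foliation on a projective manifold $Z$ is a saturated subsheaf
$\cF\subseteq T_Z$ closed under brackets, and $K_\cF=\det\cF^*$. We use two
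results of Campana and P\u aun.

\begin{theorem}[\cite{CP}]\label{thm:CP}
Let $\cH$ be a foliation on a complex projective manifold $Z$.
\begin{enumerate}
\item If $\cH$ has positive minimal slope with respect to a movable curve
class, then its leaves are algebraic.
\item Suppose that $\cH$ is induced by a surjective morphism $f:Z\to B$ with
connected fibers. Let $\Delta$ be a $\Q$-divisor with simple normal crossing
support and coefficients in $[0,1]$. If $K_Z+\Delta$ is $\Q$-linearly equivalent
to an effective divisor over a dense open subset of $B$, then $K_\cH+\Delta$ is
pseudo-effective.
\end{enumerate}
\end{theorem}
Part (1) is their Theorem~1.1. Part (2) is their Theorem~3.4, applied on the
model of their Remark~3.3 and pushed forward to $Z$. That theorem assumes that
$K_Z+\Delta$ is pseudo-effective, and only the horizontal part of $\Delta$ enters
its conclusion. The assumption is met by adding to $\Delta$ the preimage of a
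general sufficiently ample divisor on $B$.

\subsection{The foliation of a Poisson subvariety}
Assume \eqref{eq:E}, and let $Y\subseteq X_V$ be an irreducible closed Poisson
subvariety of dimension $n+1>0$ and generic rank $2r$. By \eqref{eq:E}, its ideal
is $E$-stable and $r\ge1$. Thus $A=\C[Y]$ is graded. Since its bracket is nonzero
and has degree $-1$, there is a homogeneous $s\in\C(Y)$ of degree one. Let
$\widetilde A$ be the normalization of $A$, and let
$Z\to\operatorname{Proj}\widetilde A$ be any projective resolution. A divisor on
$Z$ is called exceptional if this morphism contracts it.

For a small dense open subset $Z^\circ\subseteq Z$, the coordinate $s$ identifies
$Z^\circ\times\C^\times$ with an open subset of $Y$ on which the rank is $2r$.
By \eqref{eq:E}, its symplectic foliation is the preimage of a foliation $\cF$ of
rank $2r-1$ on $Z$. Let $\varpi$ be the symplectic form along the leaves, with the
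sign for which $\theta=\iota_E\varpi$ takes the value $Eb$ on $\{b,\cdot\}$. The
form $\varpi$ has degree one. Hence $\varpi=d\theta$, and $\theta=s\alpha$ for a
rational one-form $\alpha$ along $\cF$. Set
$$
 \sigma=\alpha\wedge(d\alpha)^{r-1},\qquad\text{so that}\qquad
 \iota_E\varpi^r=rs^r\sigma.
$$
Then $\sigma$ is a nonzero rational section of $K_\cF$.

Take $d$ such that $A_d$ generates the $d$th Veronese subalgebra. For a prime
divisor $S\subset Z$, set
$$
 \ell_S=-\frac1d\min_{a\in A_d}\ord_S(a/s^d),\qquad
 L=\sum_S\ell_SS,\qquad \Sigma=\operatorname{div}\sigma+rL.
$$
The $\Q$-divisor $L$ is the pullback of an ample $\Q$-Cartier divisor on
$\operatorname{Proj}\widetilde A$. Every homogeneous $a\in A$ satisfies
$\ord_S(a/s^{\deg a})+\ell_S\deg a\ge0$.

\begin{lemma}\label{lem:coeff}
The coefficient of $S$ in $\Sigma$ is at most zero if $S$ is not exceptional. It
is greater than $-1$ if $S$ is not $\cF$-invariant.
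\end{lemma}
\begin{proof}
A nonexceptional $S$ corresponds to a homogeneous height-one prime of
$\widetilde A$. Let $v$ be its valuation, scaled to extend $\ord_S$. Choose
$a\in A_d$ with $v(a)=0$. Then $v(s)=\ell_S$. Choose
$h_1,\ldots,h_{2r-1}\in\mathcal O_{Z,S}$ such that
$\eta=dh_1\wedge\cdots\wedge dh_{2r-1}$ generates $K_\cF$ at the generic point of
$S$. Up to a nonzero constant, the Pfaffian of the brackets of
$a,h_1,\ldots,h_{2r-1}$ is $(da\wedge\eta)/\varpi^r$. Contracting with $E$ shows
that it is a nonzero multiple of $as^{-r}\eta/\sigma$. The bracket extends to
$\widetilde A$ by \cite{Kal}, so the Pfaffian has nonnegative valuation. This
gives $\ord_S\sigma+r\ell_S\le0$.

Now suppose that $S$ is not invariant, and write $\ell=\ell_S$. Near a general
point of $S$, choose analytic coordinates with $S=\{y_1=0\}$ and $\cF$ spanned by
$\partial/\partial y_1,\ldots,\partial/\partial y_{2r-1}$. Write
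$$
 \widetilde\alpha=y_1^\ell\alpha
 =\alpha_1\frac{dy_1}{y_1}+\sum_{i=2}^{2r-1}\alpha_i\,dy_i.
$$
After moving the origin, we may assume that the complement of $S$ lies in
$Z^\circ$, and that each nonzero $\alpha_i$ is a rational power of $y_1$ times a
unit. Choose $e\ge1$ with $e\ell\in\Z$. Consider the maps given by
$$
 y_1=t^e(1+z)^e,\qquad\text{or}\qquad y_1=t^e,\ y_i=z\quad(2\le i\le 2r-1),
$$
with all other coordinates zero, and lift them to $Y$ by $s=y_1^\ell$. By the
definition of $\ell$, the lifts are holomorphic at $t=z=0$. For $t\ne0$ they are
tangent to leaves in the $z$-direction, so they are families. The corresponding
values of $\Theta$ are $e\alpha_1/(1+z)$ and $\alpha_i$, and the first family is
constant modulo $t$. Proposition~\ref{prop:regular} gives
$$
 \ord_S\alpha_1>0,\qquad\ord_S\alpha_i\ge0.
$$
In the frame $dy_1/y_1,dy_2,\ldots,dy_{2r-1}$, all coefficients of
$\widetilde\alpha$ and $d\widetilde\alpha$ therefore have nonnegative order, and
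those involving $dy_1/y_1$ have positive order. Since
$\widetilde\alpha\wedge(d\widetilde\alpha)^{r-1}=y_1^{r\ell}\sigma$, we obtain
$\ord_S\sigma+r\ell>-1$.
\end{proof}

\subsection{Existence of an open leaf}
\begin{proposition}\label{prop:open}
One has $\cF=T_Z$. Equivalently, $\dim Y=2r$.
\end{proposition}
\begin{proof}
Write $\Sigma=\Sigma_+-\Sigma_-$ with effective parts having no common component,
and let $\beta=L^{n-1}$. This movable class is zero on exceptional prime divisors
and positive on the others. By Lemma~\ref{lem:coeff}, $\Sigma_+\cdot\beta=0$.
Since $K_\cF\sim_\Q\Sigma-rL$, we have $K_\cF\cdot\beta<0$.

Let $\cH\ne0$ be the part of positive slope in the Harder--Narasimhan filtration
of $\cF$ with respect to $\beta$, see \cite[Section~2]{CP}. All slopes of
$\cF/\cH$ are nonpositive. Hence the bracket $\bigwedge^2\cH\to\cF/\cH$ vanishes,
$\cH$ is a foliation, and
\begin{equation}\label{eq:HN}
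 K_\cH\cdot\beta\le K_\cF\cdot\beta.
\end{equation}
Both sides are unchanged on passing to a higher resolution. By
Theorem~\ref{thm:CP}(1), we may assume that $\cH$ is induced by a morphism
$f:Z\to B$ with connected fibers. We show that $B$ is a point.

Otherwise, since $L$ is big, we can write $L\sim_\Q f^*M+\Gamma$ with $M$ an ample
$\Q$-divisor on $B$ and $\Gamma\ge0$. Note that $f^*M\cdot\beta>0$. After a
further resolution, the union of the supports of $\Sigma$ and $\Gamma$ has simple
normal crossings. A divisor dominating $B$ is not $\cH$-invariant, so it is not
$\cF$-invariant. By Lemma~\ref{lem:coeff}, the horizontal part $\Sigma_-^h$ of
$\Sigma_-$ has coefficients less than one. Take a small rational $\delta>0$.
Since $L$ is semiample, there is a general smooth effective
$\Gamma'\sim_\Q(r-\delta)L$ such that
$$
 \Delta=\Sigma_-^h+\delta\Gamma+\Gamma'\ \sim_\Q\ \Sigma_-^h+rL-\delta f^*M
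$$
has simple normal crossing support and coefficients in $[0,1]$.

Because $[\cH,\cF]\subseteq\cF$, the subspace $\cF/\cH$ of $f^*T_B$ is constant
along a general fiber. Hence $K_Z\sim K_\cH\sim K_\cF$ over a dense open subset of
$B$, and after shrinking it we have $K_Z+\Delta\sim_\Q\Sigma_+$ there.
Theorem~\ref{thm:CP}(2) and \eqref{eq:HN} now give
$$
 0\le(K_\cH+\Delta)\cdot\beta
  \le(\Sigma_+-\delta f^*M)\cdot\beta=-\delta f^*M\cdot\beta<0.
$$
This contradiction shows that $B$ is a point, so $\cH=\cF=T_Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:leaves}]
The connected group $\C^\times$ permutes the leaves of $X_V$. If they are finite
in number, it preserves each of them, which gives \eqref{eq:E}.

Conversely, assume \eqref{eq:E}, and let $Y$ be an irreducible closed Poisson
subvariety. By Proposition~\ref{prop:open}, the smooth points of $Y$ of rank
$\dim Y$ form one dense leaf. Its complement is a closed Poisson subvariety of
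smaller dimension. Irreducible components of Poisson varieties are Poisson, so
induction on dimension shows that $X_V$ has finitely many leaves.
\end{proof}

\section{Character growth and completion of the proofs}\label{sec:growth}
It remains to show that a failure of \eqref{eq:E} is visible in $H_V$. We follow
the comparison used in \cite{DGRZ} under a hypothesis on Zhu's algebra, and give
proofs of the estimates in the generality needed here.

\subsection{Self-dual M\"obius vertex algebras}
In this subsection $U=\bigoplus_{d\in\frac12\Z_{\ge0}}U_d$ is a M\"obius vertex
algebra with finite-dimensional graded pieces and $U_0=\C\vac$, and
$\varepsilon:U\to\C$ is the vacuum coefficient. We call $U$ \emph{self-dual} if
it has a nondegenerate invariant bilinear form. This holds exactly when $U$ is
simple and $L_1U_1=0$, see \cite{Li94,Roi}. For half-integral weights one uses
$e^{\pi iL_0}$ in place of $(-1)^{L_0}$.

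For self-dual $U$ we have $U=\C\vac\oplus\bigoplus_{h>0,\,j\ge0}\partial^jQ_h$,
where $Q_h$ is the quasiprimary space of weight $h$. The function
$\varepsilon(Y(a,z)b)$ vanishes for quasiprimary vectors of different weights. On
$Q_h$ it is $z^{-2h}$ times a nondegenerate pairing. Differentiation shows that
\begin{equation}\label{eq:pair}
 \varepsilon(a_{(2h+i+j-1)}b)\ \text{ pairs $\partial^iQ_h$ perfectly with
 $\partial^jQ_h$.}
\end{equation}
In particular, $\varepsilon(a_{(2d-1)}b)$ is nondegenerate on $U_d$.

\begin{lemma}\label{lem:bound}
If $U$ is self-dual and $g(U)<\infty$, then $H_U(t)\le e^{g(U)/t}$ for all $t>0$.
\end{lemma}
\begin{proof}
Let $\zeta=e^{2\pi i/n}$. For $a=a_1\otimes\cdots\otimes a_n$, write
$a(z)=Y(a_1,\zeta z)\cdots Y(a_n,\zeta^nz)$ and extend linearly. Its matrix
coefficients are defined by specializing rational correlation functions.
For $a,b\in(U^{\otimes n})_d$, consider the rational function
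$$
 \Phi(z)=\varepsilon\bigl(a(z)b(1)\vac\bigr).
$$
Its poles in $\C^\times$ are $n$th roots of unity and have order at most $2d$.
The coefficient of $(z-1)^{-2d}$ is the pairing $\varepsilon(a_{(2d-1)}b)$ of
$U^{\otimes n}$, up to multiplying the multihomogeneous components of $a$ and $b$
by roots of unity. Since $U^{\otimes n}$ is self-dual, for every $a\ne0$ there is
$b$ with $\Phi\ne0$.

The weight-$h$ component of $a(z)\vac$ is proportional to $z^{h-d}$, and the
restriction of $\varepsilon\circ a(z)$ to $U_h$ is proportional to $z^{-h-d}$.
Suppose that both vanish for all $h\le nd$. Then $\Phi$ vanishes to order greater
than $nd-d$ at zero and greater than $nd+d$ at infinity. It has at most $2nd$
poles, so $\Phi=0$ for every $b$, and $a=0$. We conclude that
$$
 \dim(U^{\otimes n})_d\le2\sum_{h\le nd}\dim U_h,
 \qquad\text{hence}\qquad
 H_U(t)^n\le\frac{2H_U(t/n)}{1-e^{-t/2}}.
$$
Take $n$th roots and let $n\to\infty$.
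\end{proof}

\begin{lemma}\label{lem:central}
Suppose in addition that $a_{(0)}=0$ for some nonzero $a\in U_1$. Then
$H_U(t)e^{-g(U)/t}=O(t^{1/2})$ as $t\to0^+$.
\end{lemma}
\begin{proof}
If $a_{(1)}a\ne0$, set $\mathfrak h=\C a$. Otherwise choose $b\in U_1$ with
$a_{(1)}b\ne0$ and set $\mathfrak h=\C a+\C b$. The modes of $\mathfrak h$ of nonzero
index generate a nondegenerate Heisenberg algebra of rank $k\in\{1,2\}$. Hence
$U$ is the tensor product of its Fock space and the common kernel $\Omega$ of its
positive modes. The adjoint of $h_{(m)}$ is $-h_{(-m)}$ for $h\in\mathfrak h$, so
the invariant form is nondegenerate on $\Omega$.

The commutant $K$ of $a$ is a M\"obius vertex subalgebra. Since $a_{(0)}=0$, it
equals $\Omega$ if $k=1$ and $\C[a_{(-1)},a_{(-2)},\ldots]\otimes\Omega$ if $k=2$.
In the second case the radical of the form on $K$ is $\sum_{m>0}a_{(-m)}K$. In
both cases the quotient $C$ of $K$ by the radical is self-dual and has the
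character of $\Omega$. Thus
$$
 H_U(t)=H_C(t)\prod_{m\ge1}(1-e^{-mt})^{-k}
 \ \sim\ H_C(t)\,(t/2\pi)^{k/2}e^{k\pi^2/6t}.
$$
Therefore $g(U)=g(C)+k\pi^2/6$. Apply Lemma~\ref{lem:bound} to $C$.
\end{proof}

\subsection{Comparison with the algebra at a point}
For $x\in X_V$ and $n\ge1$, let $\rho_n(x)$ be the rank of the form
$x(a_{(n-1)}b)$ on $V$. Set
$$
 N_i=\{a\in V:\ x(a_{(m)}V)=0\text{ for all }m<i-1\},
$$
so that $N_1=\ker x$. The following is
\cite[Theorem~4, Lemmas~3.1 and~3.4, Theorem~3.5]{DGRZ}.

\begin{theorem}[\cite{DGRZ}]\label{thm:DGRZ}
There is a decreasing $\frac12\Z$-indexed filtration $\mathcal G$ of $V$ with
$\mathcal G^0=V$, $N_i\subseteq\mathcal G^{i/2}$,
$\partial\mathcal G^d\subseteq\mathcal G^{d+1}$ and
$\mathcal G^d_{(m)}\mathcal G^e\subseteq\mathcal G^{d+e-m-1}$. The algebra
$\cA_x=\gr_{\mathcal G}V$ is a simple M\"obius vertex algebra with
finite-dimensional graded pieces, $(\cA_x)_0=\C\vac$ and $L_1(\cA_x)_1=0$. The
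kernel of $N_2\to(\cA_x)_1$ is $N_3+\partial N_1$, and
\begin{equation}\label{eq:ranks}
 \sum_d\dim(\cA_x)_d\,q^{2d}=1+\frac{1-q}{1+q}\sum_{n\ge1}\rho_n(x)q^n.
\end{equation}
\end{theorem}

\begin{lemma}\label{lem:compare}
One has $g(\cA_x)\le g(V)$. If $V$ is simple and self-contragredient, then also
$H_V(t)\le H_{\cA_x}(t)$ for all $t>0$.
\end{lemma}
\begin{proof}
Let $v_1,\ldots,v_n\in\ker x$ be the generators used in Lemma~\ref{lem:descent},
and let $h$ bound their conformal weights. Fix $J\ge1$ and set $\kappa=1+h/J$.
The ordered monomials in the $v_i$, with the letters carrying at most $J$
derivatives on the left, span $V$. Modulo $\mathcal G^d$ we need only those of
depth less than $d$ and length less than $2d$. There are at most
$(2d+1)^{n(J+1)}$ possibilities for the left part. The right part has at most
$d/J$ letters, so its weight is at most $\kappa d$. Hence
$$
 \dim V/\mathcal G^d\le(2d+1)^{n(J+1)}\sum_{j\le\kappa d}\dim V_j
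 \le(2d+1)^{n(J+1)}e^{td/\kappa}H_V(t/\kappa^2).
$$
Summing against $e^{-td}$ gives $g(\cA_x)\le\kappa^2g(V)$. Now let $J\to\infty$.

The rank $\rho_n$ is constant on the $\C^\times$-orbit of $x$, whose closure
contains the origin $\varepsilon$. Hence $\rho_n(x)\ge\rho_n(\varepsilon)$. If $V$
is self-dual, \eqref{eq:pair} gives
$\sum_n\rho_n(\varepsilon)q^n=(1-q)^{-2}\sum_h(\dim Q_h)q^{2h}$. The right side of
\eqref{eq:ranks} at $\varepsilon$ is then $\sum_d(\dim V_d)q^{2d}$. Setting
$q=e^{-t/2}$ proves the second assertion.
\end{proof}

\begin{proposition}\label{prop:defect}
Suppose that $V$ is simple and self-contragredient and that \eqref{eq:E} fails.
Then $H_V(t)e^{-g(V)/t}=O(t^{1/2})$.
\end{proposition}
\begin{proof}
Let \eqref{eq:E} fail at $x$, and set $a=\omega-x(\omega)\vac$. Since
$a_{(0)}=\partial$, we have $a\in N_2$, and the symbol of $a$ in $(\cA_x)_1$ has
vanishing zero mode. If the symbol were zero, then $a+\partial b\in N_3$ for some
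$b$. This would give $x(L_0v)=x(b_{(0)}v)$ for all $v$, contrary to the choice of
$x$. Apply Lemma~\ref{lem:central} to $\cA_x$, and then
Lemma~\ref{lem:compare}.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication (1)$\Rightarrow$(2) is the theorem of \cite{AK}. The solution
space of an MLDE is finite dimensional and $\mathrm{SL}_2(\Z)$-stable, so (2)
implies (3).

Assume (3), and set $f(\tau)=\chi_V(-1/\tau)$. Its integer translates span a
finite-dimensional space. Since $g(V)<\infty$, they grow at most exponentially in
$\operatorname{Im}\tau$ on vertical strips. Putting translation in Jordan form,
we see that $f$ is a finite sum of terms $\tau^je^{2\pi i\alpha\tau}h(e^{2\pi i\tau})$,
with $j\in\Z_{\ge0}$, $\alpha\in\C$ and $h$ holomorphic at zero. Hence
$$
 f(iy)=e^{ay}y^k\bigl(Q(y)+o(1)\bigr)\qquad(y\to+\infty),
$$
where $a$ is real, $k\ge0$, and $Q$ is a nonzero finite linear combination of
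functions $e^{iby}$ with $b$ real. Such a function is bounded and does not tend
to zero. For $t=2\pi/y$ we have $f(iy)=e^{ct/24}H_V(t)$. Thus $g(V)=2\pi a$, and
(4) holds.

If (1) fails, then \eqref{eq:E} fails by Theorem~\ref{thm:leaves}.
Proposition~\ref{prop:defect} gives the last assertion of the theorem. In
particular, (4) implies (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zhu}]
The algebra $\gr A(V)$ is a Poisson quotient of $R$. If (1) holds, its spectrum
has finitely many leaves, and Losev's appendix to \cite{ES} shows that $A(V)$ has
finitely many prime ideals. This gives (2).

The class $[\omega]$ is central and $A(V)$ has countable dimension, so $[\omega]$
is a scalar modulo each primitive ideal. By Zhu's correspondence \cite{Zhu},
these scalars are the lowest weights in (3). Hence (2) implies (3). If (3) holds,
then $[\omega]-\lambda$ is invertible for all but finitely many $\lambda\in\C$.
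These uncountably many inverses are linearly dependent, which gives (4).

Finally, for simple $V$, condition (4) implies \eqref{eq:E} by
\cite[Theorem~1]{DGRZ}. Theorem~\ref{thm:leaves} then gives (1).
\end{proof}

\begin{remark}
If $V$ is strongly generated in even weights, the bracket of $R$ vanishes.
For such algebras Theorem~\ref{thm:main} identifies modularity of the character
with $C_2$-cofiniteness. Condition \eqref{eq:E} implies that the class of
$\omega$ in $R$ is nilpotent, a property studied in \cite{BR,DMR}. We do not
decide whether this nilpotence alone implies \eqref{eq:E}.
\end{remark}

\end{document}
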